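\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={160mm,230mm},centering]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}[MainThm]{Corollary}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Obs}[Thm]{Observation}
\numberwithin{equation}{section}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\IA}{\mathbb{A}}
\newcommand{\IG}{\mathbb{G}}
\newcommand{\IK}{\mathbb{K}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
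\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\Jac}{\operatorname{Jac}}

\begin{document}

\title{Desingularization of fewnomials by finitely many formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that resolution of singularities can be carried out with the exponents of the equations as parameters. Once the number of variables and the number of terms are fixed, a finite list of formulas resolves all systems of polynomials, of any degree and with any coefficients. Each formula consists of a re-embedding by sparse polynomials and a single fantastack, whose rays depend polynomially on the exponents. This holds in characteristic zero, and in every characteristic outside a finite set determined by the exponents. It follows that the number of real parts of poles of Igusa's zeta function is bounded independently of the degree.
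\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Abramovich and Schober \cite{AS} showed that toric stacks desingularize binomials with \emph{combinatorially bounded complexity}: the numbers of charts and of divisors are bounded independently of the exponents and the coefficients. Their argument uses that a binomial defines a coset in the torus, so that its singularities can be read from its Newton polyhedron. This fails as soon as more terms are allowed. We prove that the conclusion nevertheless holds for polynomials with any fixed number of terms, without a nondegeneracy hypothesis.

\subsection{Setup: fewnomials and cells}
Fix positive integers $m,a,t$. We consider nonzero polynomials
\begin{equation}\label{Eq:few}
f_i=\sum_{j=1}^t c_{ij}\,x^{A_{ij}}\ \in\ K[x_1,\dots,x_m],\qquad i=1,\dots,a,
\end{equation}
over a field $K$. The exponents form a vector $A\in\IZ_{\geq0}^{mat}$, and we write $\IZ[A]$ for the ring of integer polynomials in its entries. A \emph{cell} is a subset of $\IZ_{\geq0}^{mat}$ defined by prescribing the signs of finitely many elements of $\IZ[A]$.

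\subsection{Key ingredient: fantastacks after re-embedding}\label{Sec:templates}
A \emph{template} consists of
\begin{itemize}
\item polynomials $G_1,\dots,G_N\in\IZ[A][x,T]$, where $T=(T_{ij})$ are new variables and $G_l=x_l$ for $l\leq m$;
\item an $N\times r$ matrix $M$ with entries in $\IZ[A]$;
\item a collection of sets of $N$ columns of the matrix $(\mathrm{Id}_N\mid M)$.
\end{itemize}
To apply it to \eqref{Eq:few}, evaluate at $A$ and substitute $T_{ij}=c_{ij}x^{A_{ij}}$. The $G_l$ become polynomials $g_l\in K[x]$ with a bounded number of terms, which define a closed embedding $g\colon\IA^m\to\IA^N$. We require that $M(A)$ be nonnegative and that the chosen sets of columns span the maximal cones of a simplicial subdivision $\Sigma$ of $\IR^N_{\geq0}$. The columns occurring in these sets define a homomorphism of lattices $\beta$, and so a fantastack $\rho\colon\cF_{\Sigma,\beta}\to\IA^N$ in the sense of \cite{GS}.

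Attach variables $u_1,\dots,u_N,s_1,\dots,s_r$ to the columns, the variable of an unused column being invertible. Then $\rho$ is given by the monomials $u_ls^{M_l}$, where $M_l$ is the $l$-th row of $M$. Let $Y\subset\cF_{\Sigma,\beta}$ be the proper transform of $g(\IA^m)$, that is, the closure of the part of its preimage where $s_1\cdots s_r\neq0$. Let $H_l$, for $l\leq m$, and $E_j$, for $j\le r$, be the zero loci of $u_l$ and $s_j$ on $Y$.

\subsection{Main result on simultaneous resolution}

\begin{MainThm}[See Section~\ref{Sec:proofA}]\label{Thm:A}
There is a partition of $\IZ_{\geq0}^{mat}$ into finitely many cells with the following property. To each cell one can attach a template and polynomials $\Delta,D_{ij},\nu_j\in\IZ[A]$, with $\Delta\neq0$ and $\nu_j>0$ everywhere on the cell. For every $A$ in the cell, every field $K$ in which $\Delta(A)\neq0$, and all nonzero $f_1,\dots,f_a$ of the form \eqref{Eq:few}, the template applies, and:
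\begin{enumerate}
\item $Y$ is a smooth Deligne--Mumford stack. The morphism $Y\to\IA^m$ is proper, and it is an isomorphism outside $V(x_1\cdots x_mf_1\cdots f_a)$.
\item $H_1,\dots,H_m,E_1,\dots,E_r$ are smooth divisors, possibly empty or disconnected, whose sum has simple normal crossings.
\item On $Y$ we have
\[
\operatorname{div}(f_i)=\sum_jD_{ij}(A)E_j,\qquad K_{Y/\IA^m}=\sum_j(\nu_j(A)-1)E_j,
\]
and $\langle f_1,\dots,f_a\rangle\cO_Y$ is the ideal of $\sum_jD_{0j}(A)E_j$.
\end{enumerate}
\end{MainThm}

\subsection{Remarks}
\begin{enumerate}
\item The numbers of coordinates, rays, charts and divisors are bounded in terms of $m,a,t$. For fixed $m,a,t$, the embedding and the fan are obtained from \eqref{Eq:few} by a bounded number of ring operations and comparisons of integers. Over $\IQ$ this takes time polynomial in the size of the coefficients and the \emph{logarithm} of the degree. The template does not depend on the coefficients. These influence which intersections of the divisors are empty, and the procedure never has to decide this.

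\item The freedom to use weights is necessary. Resolving $x_2^2-x_1^{2A+1}$ takes at least $A$ ordinary blow-ups.

\item Following \cite{AS}, we call the prime divisors of $\Delta(A)$ \emph{problematic}. If the exponents are at most $d\geq2$, there are $O(\log d)$ of them. The theorem is false if one tries to include a fixed characteristic $p$ for all $A$. Indeed, for $x^A-1$ with $A=p^eb$ and $p\nmid b$, some ratio $D_{1j}/\nu_j$ must take the value $p^e$. Finitely many rational functions of $A$ cannot do this for all $e$ and $b$.

\item The proof uses compactness, and we give no explicit bound on the number or size of the templates. We work over fields, including $p$-adic fields, and do not construct regular models over their rings of integers.
\end{enumerate}

\subsection{Main results on subvarieties and on polynomials with few additions}
Let $X^\circ$ be the intersection of $V(f_1,\dots,f_a)$ with the torus of $\IA^m$.

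\begin{MainThm}[See Section~\ref{Sec:proofB}]\label{Thm:B}
For each $k\geq1$, one can attach to each cell in Theorem~\ref{Thm:A} a further template satisfying {\rm(1)} and {\rm(2)}, with the following property. Suppose that $X^\circ$ is generically smooth of pure codimension $k$, and let $X$ be its reduced closure in $\IA^m$. Then $Y\to\IA^m$ is an isomorphism near the smooth locus of $X^\circ$, and the proper transform of $X$ in $Y$ is smooth and transverse to $\sum H_l+\sum E_j$.
\end{MainThm}

The method extends to nested expressions
\begin{equation}\label{Eq:nested}
f_i=\sum_{j=1}^tc_{ij}\,x^{A_{ij}}\prod_{l<i}f_l^{A'_{ijl}},\qquad i=1,\dots,a.
\end{equation}
These cover all polynomials that can be computed with a bounded number of additions and arbitrarily many multiplications.

\begin{MainThm}[See Section~\ref{Sec:proofC}]\label{Thm:C}
Theorem~\ref{Thm:A} holds for nonzero polynomials of the form \eqref{Eq:nested}. Here $A$ includes the exponents $A'_{ijl}$, and the $G_l$ are polynomials over $\IZ[A]$ in the $c_{ij}$ and in finitely many powers $x_k^\gamma$ and $f_i^\gamma$, with $\gamma\in\IZ[A]$ nonnegative on the cell.
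\end{MainThm}

\subsection{Prior work}
Toric resolution goes back to \cite{Va} for Newton nondegenerate polynomials and to \cite{GPT} for non-normal toric varieties. The versions with stacks, which avoid smooth subdivisions, are in \cite[Section~5]{AQ} and \cite{AS}. As far as we know, the nondegenerate and the binomial case are the only general ones in the literature where the size of a resolution is independent of the exponents. The general complexity estimates of \cite{BGMW} depend on the degree. Tevelev \cite{Te}, answering a question of Teissier, proved that embedded resolutions are induced by toric morphisms after a re-embedding; see also \cite{W2}. There the re-embedding is built from a given resolution.

Bounds in terms of the number of monomials are the subject of Khovanskii's theory of fewnomials \cite{Kh}, and Gabrielov \cite{Ga} obtained such bounds for multiplicities. Nonstandard exponents were used for fewnomials by Fuchs, Mantova and Zannier \cite{FMZ}. For recent announcements on the existence of resolutions in positive characteristic, see \cite{PS}. We do not use them, and what we add in positive characteristic is uniformity.

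Our strategy is that of weighted resolution \cite{ATW,McQ} in its logarithmic form \cite{Qu,AQ}, presented through W{\l}odarczyk's cobordant blow-ups \cite{W1}. The weights $w$ below are the reciprocals of the finite entries of the invariant used there, and our way of finding them is close to \cite{Br}. The vectors $\gamma/\mu$ of Section~\ref{Sec:single} span a version of Hironaka's characteristic polyhedron \cite{Hi}. We describe centers globally by Jacobian determinants. The weight count behind this appears in \cite[Section~2]{LMPZ}, and the construction resembles Kohn's multiplier algorithm \cite{Ko}. We prove all the statements about resolution that we need.

\subsection{Computational motivation}
One aim of \cite{AS} is to control $p$-adic integrals with large exponents. Theorem~\ref{Thm:A} gives their denominators for all fewnomials, and for every $p$.

\begin{MainCor}[See Section~\ref{Sec:proofD}]\label{Cor:D}
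In Theorem~\ref{Thm:A} or~\ref{Thm:C}, let $K$ be a finite extension of $\IQ_p$ whose residue field has $q$ elements. For a locally constant function $\varphi$ on $K^m$ with compact support,
\[
\prod_{j=1}^r\Bigl(1-q^{-\nu_j(A)-\sum_{i\geq1}D_{ij}(A)\tau_i}\Bigr)\cdot\int_{K^m}\varphi\prod_{i=1}^a|f_i|^{\tau_i}\,|dx|
\]
is a Laurent polynomial in the $q^{-\tau_i}$. In particular, the poles of Igusa's zeta function of a polynomial with $t$ terms in $m$ variables have a number of real parts bounded in terms of $m$ and $t$. These real parts are values of finitely many universal rational functions of the exponents.
\end{MainCor}

\subsection{Summary}
Section~\ref{Sec:basics} shows that a tower of weighted blow-ups is induced by one fantastack. Section~\ref{Sec:jac} produces global equations for centers by differentiation. The main step is Section~\ref{Sec:param}, where we show that finitely many local normal forms suffice for all exponents, coefficients and points. In Section~\ref{Sec:single} we find one sequence of blow-ups that handles all these normal forms at once. The main results are deduced in Section~\ref{Sec:main}.

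\section{Basics on weighted blow-ups and fantastacks}\label{Sec:basics}

Until Section~\ref{Sec:main}, the field $K$ is algebraically closed and all points are closed.

A \emph{filtration} of a ring $O$ is a decreasing family of ideals $F^\lambda$, $\lambda\in\IQ$, with $F^\lambda=O$ for $\lambda\leq0$ and $F^\lambda F^\mu\subset F^{\lambda+\mu}$. A \emph{weighted set} $\cC$ is a set of pairs $(h,\lambda)$ with $h\in O$ and $\lambda>0$. It generates a filtration $\langle\cC\rangle$, whose ideal of weight $\lambda$ is generated by the products of members of $\cC$ of total weight at least $\lambda$. We write $V(\cC)$ for the common zero set of its members.

\subsection{Towers}
We construct smooth irreducible varieties $B_0=\IA^m,B_1,B_2,\dots$ inductively. The variety $B=B_r$ has dimension $n=m+r$ and carries regular functions $z_1,\dots,z_n$, with $z=x$ for $r=0$. For a point $\xi$, put $S(\xi)=\{i\mid z_i(\xi)=0\}$. The $z_i$ with $i\in S(\xi)$ will be part of a regular system of parameters of $\hO_\xi$. By \emph{coordinates} at $\xi$ we mean elements $y_1,\dots,y_e\in\hO_\xi$ completing them to such a system.

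Write $s_j=z_{m+j}$. The function field of $B$ will be $K(x,s_1,\dots,s_r)$, and the torus $G=\IG_m^r$ acts on $B$ by scaling the $s_j$ and fixing $x$. A function is \emph{homogeneous} if it is a polynomial in $x$ times a Laurent monomial in the $s_j$.

\begin{Def}\label{Def:center}
A \emph{center} on $B$ is a finite weighted set $\cJ$ of regular homogeneous functions, not all zero, with integer weights, together with $b\in\IZ_{\geq0}^n$ and $\kappa\in\IZ_{\geq0}$, subject to two conditions. First, $(z_i,b_i)\in\cJ$ whenever $b_i>0$. Second, at each $\xi\in V(\cJ)$ there are \emph{adapted} coordinates $y$ and positive integers $d_1,\dots,d_k$ with sum $\kappa$ such that
\[
\langle\cJ\rangle=\bigl\langle(y_j,d_j)_{j\leq k},\ (z_i,b_i)_{b_i>0}\bigr\rangle\quad\text{in }\hO_\xi .
\]
With a new variable $\sigma$, the \emph{blow-up} of this center is
\[
B'=\Spec_B\cO_B\bigl[\sigma,\ h/\sigma^\lambda\mid(h,\lambda)\in\cJ\bigr]\ \setminus\ V\bigl(h/\sigma^\lambda\mid(h,\lambda)\in\cJ\bigr),
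\]
with $z_i'=z_i/\sigma^{b_i}$ and $z'_{n+1}=\sigma$. A sequence $B_r\to\dots\to B_0$ of such blow-ups is a \emph{tower}.
\end{Def}

This is the cobordant blow-up of \cite{W1}. The algebra above is the extended Rees algebra of $\langle\cJ\rangle$, so it can be computed over $\hO_\xi$ from the adapted coordinates. This gives the following standard facts; see \cite{W1,QR}.
\begin{enumerate}
\item[(B1)] Over $B\setminus V(\cJ)$, the variety $B'$ is the product with $\IG_m$, with coordinate $\sigma$.
\item[(B2)] Let $\xi'\in B'$ lie over $\xi\in V(\cJ)$. Put $y_j'=y_j/\sigma^{d_j}$, where $d_j=0$ for $j>k$. Then $\sigma$, the $y'_j-y_j'(\xi')$, and the $z_i'-z_i'(\xi')$ with $i\in S(\xi)$ form a regular system of parameters at $\xi'$. The $y_j'$ with $d_j>0$ and the $z_i'$ with $b_i>0$ do not all vanish at $\xi'$.
\item[(B3)] The morphism $[B'/\IG_m]\to B$ is the stack-theoretic weighted blow-up, and is proper.
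\end{enumerate}
Thus $B'$ again has the properties required of $B$. By induction, $[B/G]\to\IA^m$ is proper, and $B\setminus V(s_1\cdots s_r)=U\times G$ for a dense open $U\subset\IA^m$. Moreover, $B$ is open in the spectrum of the algebra generated by the $z_i$ and the functions $h/\sigma^\lambda$ of all steps. We call these functions the \emph{generators} of the tower.

If $\Omega$ generates the top logarithmic forms on $(B,V(z_1\cdots z_n))$, then $\sigma^{-\kappa}\Omega\wedge d\log\sigma$ does so on $B'$, by (B1) and (B2). Hence we may take
\begin{equation}\label{Eq:Omega}
\Omega=\frac{dx_1\wedge\dots\wedge dx_m\wedge d\log s_1\wedge\dots\wedge d\log s_r}{z_1\cdots z_m\,s_1^{\nu_1}\cdots s_r^{\nu_r}},
\end{equation}
where each blow-up appends the exponent $\nu_{r+1}=\kappa+\sum_{i\leq m}b_i+\sum_{j\le r}b_{m+j}\nu_j$.

\subsection{From a tower to a fantastack}

\begin{Prop}\label{Prop:fanta}
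For every tower, $[B/G]$ is the proper transform $Y$ of an embedded $\IA^m\subset\IA^N$ in a fantastack as in Section~\ref{Sec:templates}, with $u_l=z_l$ for $l\leq m$. The stabilizers of $G$ on $B$ are finite. They are \'etale if the weights of all centers are invertible in $K$.
\end{Prop}

\begin{proof}
Write the generators as $g_l/s^{W_l}$, $l=1,\dots,N$, beginning with $z_1,\dots,z_m$, for which $g_l=x_l$ and $W_l\geq0$. Let $M_l$ be the positive part of $W_l$. The divisors $V(s_j)$ have no common components, so $u_l=g_l/s^{M_l}$ is regular on $B$. Every generator is a monomial in $u$ and $s$. Hence $B$ is open and dense in $\overline B=\Spec K[u,s]\subset\IA^{N+r}$.

Let $\sigma_j$ be the variable introduced at step $j$. These form a basis of the group of Laurent monomials in $s_1,\dots,s_r$. Grade by $\deg x_l=0$ and $\deg\sigma_j=-\varepsilon_j$, where $\varepsilon_j$ is the $j$-th unit vector of $\IZ^r$. A generator $h/\sigma_j^\lambda$ has degree in $\lambda\varepsilon_j+\sum_{i<j}\IZ\varepsilon_i$. At any point of $B$, one such generator is nonzero for each $j$. Their degrees form a triangular basis of $\IQ^r$, with weights on the diagonal. This proves the statements on stabilizers.

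Choose $\theta\in\IZ^r$ with $\theta_1\gg\dots\gg\theta_r>0$. It lies in the cone of each of these finitely many triangular bases, and on no hyperplane spanned by degrees of the variables $u,s$. Let $U_\theta\subset\IA^{N+r}$ be the set of points where $\theta$ lies in the cone spanned by the degrees of the nonzero variables. Then $B\subset U_\theta$.

The columns of $(\mathrm{Id}_N\mid M)$ are Gale dual to the degrees, and the cone they span is $\IR^N_{\geq0}$. We use the description of toric quotients for a generic character \cite[Chapter~14]{CLS}: the complements of the $r$-element sets of variables whose degree cone contains $\theta$ index the maximal cones of a simplicial fan $\Sigma$, and the support of $\Sigma$ is the cone spanned by all columns. Variables belonging to no cone are invertible on $U_\theta$ and cancel against a quotient of $G$. So $[U_\theta/G]=\cF_{\Sigma,\beta}$, and this stack is separated because $\Sigma$ is simplicial and each ray carries one used column.

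Now $Y=[(\overline B\cap U_\theta)/G]$ contains $[B/G]$ as a dense open substack. The latter is proper over $\IA^N$, so the two are equal.
\end{proof}

\begin{Ex}
The polynomial $f=(x_1^{A_1}-x_2^{A_2})^2-x_1^{A_3}$, with $A_1,A_2>0$ and $A_3>2A_1$, is degenerate for its Newton polyhedron. Put $g=x_1^{A_1}-x_2^{A_2}$ and $d=A_2(A_3-2A_1)$, and assume $2A_1d\neq0$ in $K$. Blow up $\{(x_1,A_2),(x_2,A_1)\}$ and then $\{(g/\sigma_1^{A_1A_2},d),(\sigma_1,2)\}$. The result is described by the embedding $(x_1,x_2,g)$ and the matrix
\[
M=\begin{pmatrix}A_2&2A_2\\A_1&2A_1\\A_1A_2&A_2A_3\end{pmatrix}.
\]
Here $B_2$ is the hypersurface $u_1^{A_1}-u_2^{A_2}=s_2^du_3$ with $V(u_1,u_2)$ and $V(u_3,s_1)$ removed, and
\[
f=s_1^{2A_1A_2}s_2^{2A_2A_3}\bigl(u_3^2-s_1^du_1^{A_3}\bigr).
\]
The last factor is smooth and transverse to $V(u_1u_2s_1s_2)$. One formula therefore serves all exponents in this cell.
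\end{Ex}

\section{Jacobian filtrations: generalities}\label{Sec:jac}

A center may have arbitrarily many components, as $V(x^A-1)$ shows. We therefore need equations for it that do not rely on local choices.

\subsection{Brackets}
Let $\xi\in B$. The \emph{logarithmic derivations} of $\hO_\xi$ form the free module with basis $\partial_j=\partial/\partial y_j$ and $z_i\,\partial/\partial z_i$, $i\in S(\xi)$. A \emph{bracket of order $j$} of $h_1,\dots,h_j$ is a determinant $\det(\delta_ih_l)$, where $\delta_1,\dots,\delta_j$ are logarithmic derivations.

A \emph{weight sequence} of length $k\geq0$ is a sequence of rational numbers $w_1\geq\dots\geq w_k>0$, continued by zeros. We order weight sequences lexicographically.

\begin{Def}
For a filtration $F$ of $\hO_\xi$, let $\Jac_{w,j}F$ be the filtration generated by $F$ and the brackets of order $i\leq j$ of elements $h_l\in F^{\lambda_l}$ with $\lambda_l>0$, placed in weight
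\begin{equation}\label{Eq:weight}
\lambda_1+\dots+\lambda_i-(w_1+\dots+w_i).
\end{equation}
We say that $F$ is \emph{$w$-closed} if $\Jac_{w,n}F=F$. For an ideal $I$, let $F_{w,j}(I;\ell)$ be the result of applying $\Jac_{w,j}$ a total of $\ell$ times to the filtration generated by $I$ in weight $1$. Let $F_{w,j}(I)$ be the union over $\ell$. We omit $j$ when $j=n$. The ideal $I$ is \emph{$w$-singular} at $\xi$ if $F_w(I)$ contains no unit in positive weight.
\end{Def}

Note that $F_{w,j}$ depends only on $w_1,\dots,w_j$, and grows when these decrease.

\begin{Lem}\label{Lem:Leibniz}
Let $w$ have length $k$.
\begin{enumerate}
\item $\Jac_{w,j}\langle\cC\rangle$ is generated by $\cC$ and the brackets of order at most $j$ of members of $\cC$, with the weights \eqref{Eq:weight}.
\item A filtration generated by $(y_j,w_j)_{j\leq k}$ and by weighted monomials in the $z_i$ is $w$-closed.
\item Let $j\leq k+1$ and $y_i\in F^{w_i}$ for $i<j$. If a logarithmic derivation $\delta$ kills $y_1,\dots,y_{j-1}$, then $\delta F^\lambda\subset(\Jac_{w,j}F)^{\lambda-w_j}$.
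\end{enumerate}
\end{Lem}

\begin{proof}
For (1), write each $h_l$ as a combination of products of members of $\cC$, and apply the Leibniz rule in each column. Expand along the columns in which a coefficient was differentiated. Each resulting term is a multiple of a product of members and of one bracket of members, of the same or lower order. It has at least the required weight.

For (2), use (1). The column of a monomial is divisible by that monomial, so expansion reduces us to brackets of distinct $y_j$. For these, \eqref{Eq:weight} is at most $0$.

For (3), $\delta h$ is the bracket of $y_1,\dots,y_{j-1},h$ with respect to $\partial_1,\dots,\partial_{j-1},\delta$.
\end{proof}

\begin{Obs}\label{Obs:global}
Let $I$ be generated by finitely many regular homogeneous functions, and let $\cC_0$ consist of these in weight $1$. Obtain $\cC_{\ell+1}$ from $\cC_\ell$ by adding the functions
\begin{equation}\label{Eq:global}
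dh_1\wedge\dots\wedge dh_i\wedge\omega\,/\,\Omega
\end{equation}
whose weight \eqref{Eq:weight} is positive. Here the $h_l$ run through $\cC_\ell$, and $\omega$ runs through the products of $n-i$ forms taken among the $d\log z_l$ and the differentials of the generators of the tower. These forms generate the logarithmic differentials everywhere. So Lemma~\ref{Lem:Leibniz}(1) shows that the finite set $\cC_\ell$ generates $F_w(I;\ell)$ at \emph{every} point of $B$.

In the basis $d\log x_l,\,d\log s_j$, the differential of $gs^W$ has the coefficients $(x_l\,\partial g/\partial x_l)s^W$ and $W_jgs^W$. Hence \eqref{Eq:global} is homogeneous, and it is computed by ring operations and the operators $x_l\,\partial/\partial x_l$.
\end{Obs}

\subsection{Forced coordinates and blow-ups}
Coordinates $y$ are \emph{forced} by $(I,w)$ if $y_j\in F_{w,j}(I)^{w_j}$ for all $j\leq k$.

\begin{Lem}\label{Lem:forced}
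Let $y_j\in F_{w,j}(I;\ell)^{w_j}$ for $j\leq k$, and suppose that the $y_j-y_j(\xi)$ are part of a system of coordinates. If $v<w$, then $F_v(I;\ell+1)$ contains a unit in positive weight.
\end{Lem}

\begin{proof}
Let $j$ be the first index with $v_j\neq w_j$, so that $j\le k$. Then $y_i\in F_v(I;\ell)^{w_i}$ for $i\leq j$. The bracket $\det(\partial_iy_l)_{i,l\leq j}=1$ has weight $w_j-v_j>0$.
\end{proof}

\begin{Lem}\label{Lem:transform}
Let $B'\to B$ be a blow-up and $\xi'\mapsto\xi$. Let $L$ be a common denominator of the $w_j$, and let $W\geq0$ be a multiple of $L$. If $\xi\in V(\cJ)$, assume that $d_j=Ww_j$ for all $j$. Suppose $I\hO_{\xi'}=\sigma^WI'$. Then
\[
F_{w,j}(I)^\lambda\subset\sigma^{W\lambda}F_{w,j}(I')^\lambda\qquad\text{for all $j$ and all }\lambda\in\tfrac1L\IZ_{>0}.
\]
\end{Lem}

\begin{proof}
The preimages in $\hO_\xi$ of the right hand sides form a filtration, which we extend to $\lambda\in\IQ$ by rounding up. It contains $I$ in weight $1$, so it suffices to show that it is stable under $\Jac_{w,j}$. We need only consider brackets with respect to distinct basis derivations.

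If $\xi\in V(\cJ)$, these derivations extend to $\sigma^{-Ww_l}\partial/\partial y_l'$ and $z_l'\,\partial/\partial z_l'$, which kill $\sigma$. So a bracket of order $i$ of elements $\sigma^{W\lambda_l}h_l'$ equals $\sigma^{W\lambda}$ times a bracket of the $h_l'$, where $\lambda$ is at least \eqref{Eq:weight}. If $\xi\notin V(\cJ)$, then $\sigma$ is a unit, and every logarithmic derivation extends to one of $\hO_{\xi'}$ by (B1).
\end{proof}

\begin{Def}\label{Def:prepared}
Let $\cB$ be a finite set of pairs $(\gamma,\mu)$, with $\gamma\in\IZ^n_{\geq0}$ and with $\mu>0$ in the group generated by $1$ and the $w_j$. The ideal $I$ is \emph{$(w,\cB,\ell)$-prepared} at $\xi$ if each $\gamma$ is nonzero and supported on $S(\xi)$, and there are coordinates with $y_j\in F_{w,j}(I;\ell)^{w_j}$ for $j\leq k$ and
\[
F_w(I;\ell)=\bigl\langle(y_j,w_j)_{j\leq k},\ (z^\gamma,\mu)_{(\gamma,\mu)\in\cB}\bigr\rangle .
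\]
\end{Def}

By Lemma~\ref{Lem:Leibniz}(2), this condition persists when $\ell$ increases, and it implies that $I$ is $w$-singular at $\xi$.

\section{Exponents as parameters}\label{Sec:param}

\subsection{Sign patterns and formulas}
Each $A\in\IZ_{\geq0}^{mat}$ defines a map $P\mapsto\operatorname{sign}P(A)$ on $\IZ[A]$. The closure of the set of these maps in $\{-1,0,1\}^{\IZ[A]}$ is compact. We call its elements \emph{sign patterns}, and we fix one, $\alpha$, until the end of Section~\ref{Sec:single}. The set $\alpha^{-1}(0)$ is a prime ideal, and $\alpha$ makes
\[
\Lambda=\IZ[A]/\alpha^{-1}(0)
\]
a countable ordered Noetherian domain.

An \emph{instance} is a triple $(A,K,c)$ defining nonzero polynomials \eqref{Eq:few}. For a finite set $\Phi\subset\IZ[A]$, it is \emph{$\Phi$-close} to $\alpha$ if every $P\in\Phi$ satisfies
\[
\operatorname{sign}P(A)=\alpha(P),\qquad\text{and}\qquad P(A)\neq0\text{ in }K\ \text{ if }\alpha(P)\neq0.
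\]
A statement holds \emph{near $\alpha$} if, for some $\Phi$, it holds for all $\Phi$-close instances. No condition is placed on the coefficients $c$. Near $\alpha$, evaluation at $A$ is a homomorphism $\Lambda\to\IZ$, and it preserves any finite set of inequalities given in advance.

A \emph{formula} is an expression $Gs^W$ with $G\in\Lambda[x,T]$ and $W\in\Lambda^r$. Substituting $T_{ij}=c_{ij}x^{A_{ij}}$ turns it into a homogeneous function. A \emph{symbolic tower} is a finite sequence of data $(\cJ,b,\kappa)$, made of formulas and elements of $\Lambda$, which evaluates to a tower for all instances near $\alpha$. A formula is \emph{regular} if it is regular on $B$ near $\alpha$. The $z_i$ and the generators of a symbolic tower are regular formulas. Since $x_l\,\partial/\partial x_l$ multiplies the term $c_{ij}x^{A_{ij}}$ by an entry of $A$, the operation \eqref{Eq:global} takes regular formulas to regular formulas.

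Let $\cW$ be the set of weight sequences of length $k\leq m$ such that for each $j\leq k$ there is a relation $\eta_1w_1+\dots+\eta_jw_j=1$ with $\eta_i\in\IZ_{\geq0}$ and $\eta_j>0$. Given $w_1,\dots,w_{j-1}$, only finitely many possible values of $w_j$ exceed a given positive number. Hence \emph{$\cW$ contains no infinite strictly increasing sequence}.

The goal of this section is the following finiteness statement.

\begin{Prop}\label{Prop:prep}
Let $I$ be generated by finitely many regular formulas on a symbolic tower. There are an integer $\ell$ and finitely many pairs $(w,\cB)$, with $w\in\cW$ and $\cB\subset\Lambda^n\times\IQ_{>0}$ finite, such that the following holds near $\alpha$: at every point of $V(I)$, the ideal $I$ is $(w,\cB,\ell)$-prepared for one of these pairs.
\end{Prop}

\subsection{Uniform power series}\label{Sec:uniform}
Choose finite sets $\Phi_1\subset\Phi_2\subset\cdots$ exhausting $\IZ[A]$. For each $\iota\geq1$, suppose we are given a $\Phi_\iota$-close instance over a field $K_\iota$, and a point $\xi_\iota$ of the corresponding variety $B$. Fix a nonprincipal ultrafilter on the indices, to which ``almost all $\iota$'' refers. The ultraproduct $\IK$ of the $K_\iota$ contains $\Lambda$, so it has characteristic zero. For almost all $\iota$, the set $S(\xi_\iota)$ equals a fixed set $S$.

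Let $\Lambda^\sharp\subset\Lambda\otimes\IQ$ be the ring generated by the binomial coefficients $\binom\gamma j$, for $\gamma\in\Lambda$ and $j\geq0$. Every homomorphism $\Lambda\to\IZ$ extends to $\Lambda^\sharp\to\IZ$. Consider the finitely generated flat $\Lambda$-subalgebras $R\subset\IK$. By generic freeness, every finite subset of $\IK$ lies in one of them. Flatness gives
\[
R^\sharp:=R\otimes_\Lambda\Lambda^\sharp\ \subset\ R\otimes\IQ\ \subset\ \IK .
\]
Since $R$ is finitely presented, its inclusion in $\IK$ is represented by $\Lambda$-algebra homomorphisms $R\to K_\iota$, defined for almost all $\iota$. Any two choices agree for almost all $\iota$. They extend to
\begin{equation}\label{Eq:spec}
R^\sharp\longrightarrow K_\iota ,
\end{equation}
and each element of $R^\sharp$ is represented in $\IK$ by its images.

Let $\cR$ be the union of the complete monoid rings $R^\sharp[[y_1,\dots,y_e]][[z^\Gamma]]$, where $e=n-|S|$, the ring $R$ is as above, and $\Gamma$ runs through the finitely generated submonoids of $\Lambda^S_{\geq0}$. Applying \eqref{Eq:spec} to the coefficients and evaluating the exponents, we specialize each element of $\cR$ to an element of $K_\iota[[y,(z_i)_{i\in S}]]$, for almost all $\iota$. This respects sums, products, constant terms, and the derivations $\partial_j$ and $z_i\,\partial/\partial z_i$. All coefficients of a series are specialized by the same homomorphism. Therefore an identity in $\cR$ holds \emph{to all orders} for almost all $\iota$, even when the $K_\iota$ have positive characteristic.

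Given coordinates at the points $\xi_\iota$, a sequence $h_\iota\in\hO_{\xi_\iota}$ is \emph{uniform} if it is the specialization of an element of $\cR$ for almost all $\iota$. We drop the index $\iota$ from now on.

\begin{Lem}\label{Lem:series}\leavevmode
\begin{enumerate}
\item If $U\in\cR$ has nonzero constant term, then it is a unit, and $U^\gamma$ is uniform for every $\gamma\in\Lambda$.
\item Uniformity is preserved by substituting uniform series without constant term for the $y_j$, and products of a nonconstant monomial and a uniform unit for the $z_i$. The new variables may differ from the old ones.
\item If coordinates $\tilde y$ are uniform with respect to $y$, then every sequence uniform with respect to $y$ is uniform with respect to $\tilde y$.
\item Every $h\in\cR$ is a finite sum $\sum_{l=1}^qQ_lU_l$, where the $Q_l$ are distinct monomials occurring in $h$ and the $U_l$ are units. There is an integer combination $\delta$ of the $y_j\partial_j$ and $z_i\,\partial/\partial z_i$ such that each $Q_l$ lies in the ideal $\langle h,\delta h,\dots,\delta^{q-1}h\rangle$ of $\cR$.
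\end{enumerate}
\end{Lem}

\begin{proof}
(1) Enlarge $R$ to contain the constant term $U_0$, its inverse, and the element $U_0^\gamma\in\IK$ obtained by taking the power in each $K_\iota$. With $U=U_0(1+U_1)$, the series $U_0^\gamma\sum_j\binom\gamma jU_1^j$ specializes to the required power.

(2) Adjoin to $R$ the constants arising in (1) from the finitely many generators of $\Gamma$. The substitution is then a continuous homomorphism between two of the complete rings above, and it commutes with specialization.

(3) The constant term of $\det(\partial_i\tilde y_j)$ is nonzero in $\IK$. Invert it in $R$, apply the formal inverse function theorem, and use (2).

(4) By Dickson's lemma, the monomials of $h$ have finitely many minimal elements $Q_l$ for divisibility in $\IZ_{\geq0}^e\times\Gamma$. Grouping terms gives the sum. Choose $\delta$ so that its eigenvalues $\chi_l\in\Lambda$ on the $Q_l$ are distinct. Then $\delta^ih=\sum_lQ_l\,(\delta+\chi_l)^iU_l$, and $(\delta+\chi_l)^iU_l$ has constant term $\chi_l^iU_l(0)$. By Vandermonde's formula, the determinant of this system, for $0\leq i<q$, is a unit.
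\end{proof}

\begin{Lem}\label{Lem:uniform}
For every symbolic tower and every sequence of points as above, there are coordinates in which all regular formulas are uniform.
\end{Lem}

\begin{proof}
We first show that it suffices to make the units $z_i$, $i\notin S$, uniform. A formula is a finite $\IK$-combination of monomials $z^\gamma$ with $\gamma\in\Lambda^n$. By Lemma~\ref{Lem:series}(1), it then has the form $h/z^\gamma$ with $h\in\cR$ and $\gamma\in\Lambda_{\geq0}^S$. If it is regular, then $z^\gamma$ divides $h$ for almost all $\iota$. The ideal $\langle z^\gamma\rangle$ is stable under logarithmic derivations, so $z^\gamma$ divides each monomial $Q_l$ of Lemma~\ref{Lem:series}(4) for almost all $\iota$. The corresponding inequalities therefore hold in $\Lambda$, and $h/z^\gamma\in\cR$.

Now use induction on the length of the tower. On $B_0$, take the coordinates $x_i-x_i(\xi)$ for $i\notin S$. Consider a blow-up $B'\to B$ and points $\xi'\mapsto\xi$, and choose coordinates at $\xi$ by induction.

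Suppose $\xi\notin V(\cJ)$ for almost all $\iota$. Add the coordinate $\sigma-\sigma(\xi')$ and substitute $z_i=z_i'\sigma^{b_i}$. All $z_i'$ are uniform by Lemma~\ref{Lem:series}(1) and~(2).

Otherwise $\xi\in V(\cJ)$ for almost all $\iota$. We claim that the adapted pairs $(y_j,d_j)$, $j\leq k$, can be chosen in $\cJ$. Indeed, $y_j\in\langle\cJ\rangle^{d_j}$ and all members of $\cJ$ vanish at $\xi$. Comparing linear terms gives $(h,\lambda)\in\cJ$ with $\lambda\geq d_j$ such that the monomial $y_j$ occurs in $h$. Since $h\in\langle\cJ\rangle^\lambda$, we have $\lambda=d_j$. The automorphism $y_j\mapsto h$ maps each $\langle\cJ\rangle^\mu$ into itself, hence onto itself, as $\hO_\xi$ is Noetherian. So we may replace $y_j$ by $h$, for one $j$ after another. This proves the claim.

Complete these $k$ functions by some of the coordinates given by induction. There are only finitely many choices, so the same choice works for almost all $\iota$. In particular $d_j\in\Lambda$. By Lemma~\ref{Lem:series}(3), regular formulas on $B$ are uniform in the resulting adapted coordinates. In the parameters of (B2), the substitution $y_j=\sigma^{d_j}y_j'$, $z_i=\sigma^{b_i}z_i'$ is of the kind allowed in Lemma~\ref{Lem:series}(2). Hence all $z_i'$ are uniform.
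\end{proof}

\subsection{Proof of Proposition~\ref{Prop:prep}}
There are countably many triples $(w,\cB,\ell)$. Enumerate them. If the proposition fails, then for each $\iota$ there are a $\Phi_\iota$-close instance and a point $\xi_\iota\in V(I)$ at which $I$ is prepared for none of the first $\iota$ triples. We obtain a contradiction by finding one triple that works for almost all $\iota$.

By Lemma~\ref{Lem:uniform}, we may represent each generator $f$ of $I$ by an element of $\cR$. Let $\bar f\in\IK[[y]]$ be the sum of its terms not involving $z$.

\smallskip
\emph{Step 1: the weights.} Put $w_0=1$. We construct $w_1\geq\dots\geq w_j>0$, and coordinates in which the generators remain uniform, such that:
\begin{enumerate}
\item[(a$_j$)] $y_i\in F_{w,i}(I;\ell)^{w_i}$ for $i\leq j$ and almost all $\iota$, with $\ell$ independent of $\iota$;
\item[(b$_j$)] each $\bar f$ has weight at least $1$ in the filtration of $\IK[[y]]$ generated by $(y_i,w_i)_{i<j}$ and by the maximal ideal in weight $w_j$.
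\end{enumerate}
For $j=0$ this says that $\xi\in V(I)$. Given $j$, consider the monomials $y^\eta$ of the series $\bar f$ with $\sum_{i\leq j}\eta_iw_i<1$. If there are none, stop and set $k=j$. Otherwise put
\[
w_{j+1}=\max_\eta\ \frac{1-\sum_{i\leq j}\eta_iw_i}{\sum_{i>j}\eta_i}.
\]
By (b$_j$), the denominators are positive and the quotients are at most $w_j$. The maximum exists because the numerators take finitely many values. Condition (b$_{j+1}$) now holds, and it does not depend on the coordinates after $y_j$.

Let the maximum be attained by the monomial $y^\eta$ of $\bar f$. After permuting the coordinates following $y_j$, we have $\eta_{j+1}>0$. Let $\eta'$ be obtained by lowering this entry by one, and put $h=\partial^{\eta'}f$. By (b$_{j+1}$), the monomial $y^{\eta'}$ does not occur in $\bar f$, so $h$ has no constant term. The coefficient of $y_{j+1}$ in $h$ is nonzero, since $\IK$ has characteristic zero. By Lemma~\ref{Lem:Leibniz}(3), at the cost of one application of $\Jac_{w,j+1}$, the derivation $\partial_i$ lowers weights by at most $w_i$ if $i\leq j$, and by at most $w_{j+1}$ if $i>j$. So $h\in F_{w,j+1}(I;\ell+|\eta|)^{w_{j+1}}$. Replacing $y_{j+1}$ by $h$, as Lemma~\ref{Lem:series}(3) permits, gives (a$_{j+1}$). The process stops after at most $e$ steps.

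\smallskip
\emph{Step 2: the monomials.} In the final coordinates, write each generator as $f=\sum Q_lU_l$, as in Lemma~\ref{Lem:series}(4). Let $\cB$ consist of the pairs $(\gamma,1-\eta\cdot w)$ for which some $Q_l=y^\eta z^\gamma$ has $\eta\cdot w<1$. The stopping rule shows that $\gamma\neq0$. Let $F$ be generated by $(y_j,w_j)_{j\leq k}$ and the $(z^\gamma,\mu)$ with $(\gamma,\mu)\in\cB$. It contains $I$ in weight $1$ and is $w$-closed, so $F_w(I)\subset F$.

Conversely, by (a$_k$) and Lemma~\ref{Lem:Leibniz}(3), the operators $y_j\partial_j$ and $z_i\,\partial/\partial z_i$ preserve each $F_w(I)^\lambda$. Here we use $w_{k+1}=0$. Lemma~\ref{Lem:series}(4) gives $Q_l\in F_w(I)^1$, and applying $\partial^\eta/\eta!$ gives $z^\gamma\in F_w(I)^{1-\eta\cdot w}$. The number of differentiations used does not depend on $\iota$. Hence $F_w(I;\ell)=F$ for some fixed $\ell$ and almost all $\iota$.

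\smallskip
\emph{Step 3: the length.} The relations defining $\cW$ hold by Step 1, and it remains to see that $k\leq m$. The homogeneous functions in $\cC_\ell$ vanish at $\xi$, hence on its $G$-orbit. This orbit has dimension $r$ by Proposition~\ref{Prop:fanta}. The ideal generated by these functions in $\hO_\xi$ contains $y_1,\dots,y_k$. So $k\leq n-r=m$. \qed

\section{Principalizing a single ideal}\label{Sec:single}

\begin{Thm}\label{Thm:princ}
Let $I$ be generated by finitely many regular formulas on a symbolic tower, and assume that $I\neq0$ near $\alpha$. The symbolic tower can be extended so that, near $\alpha$, the pullback of $I$ is generated by a fixed monomial $s^D$, with exponents in $\Lambda_{\geq0}$. Each new center lies in the zero set of one of the current functions $z_i$ or in the preimage of $V(I)$.
\end{Thm}

Take the data of Proposition~\ref{Prop:prep}. If there are no pairs, then $I$ is the unit ideal. Otherwise let $w$ be the least weight sequence among them, of length $k$ and with common denominator $L$. We will blow up, dividing $I$ by powers of the new variables, until
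\begin{equation}\label{Eq:goal}
\text{the resulting ideal is nowhere $v$-singular, for any $v\leq w$.}
\end{equation}
This suffices. When Proposition~\ref{Prop:prep} is applied again, pairs with weight sequence at most $w$ occur at no point and can be discarded. So the least weight sequence increases strictly in $\cW$, and the process ends.

All assertions below hold for every instance near $\alpha$. All choices depend only on signs of elements of $\Lambda$.

\subsection{Three moves}
Let $\cC=\cC_{\ell+1}$ be the set of Observation~\ref{Obs:global} for $w$, and put $Z=V(\cC)$. Let $\cB$ be the union of the sets paired with $w$. We will maintain the following conditions.
\begin{enumerate}
\item[(i)] $I$ is nowhere $v$-singular, for any $v<w$.
\item[(ii)] $\cC$ contains the generators of $I$ in weight $1$, and $\langle\cC\rangle\subset F_w(I)$ at every point.
\item[(iii)] At each $\xi\in Z$ there are coordinates $y$ forced by $(I,w)$, and a subset $\cB_\xi\subset\cB$ whose monomials $z^\gamma$ are regular at $\xi$, such that
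\[
\langle\cC\rangle=\bigl\langle(y_j,w_j)_{j\leq k},\ (z^\gamma,\mu)_{(\gamma,\mu)\in\cB_\xi}\bigr\rangle .
\]
\end{enumerate}
They hold at the start. Indeed, Lemma~\ref{Lem:forced} gives (i), and it also shows that points prepared for a weight sequence greater than $w$ lie outside $Z$.

For $W\in L\Lambda_{>0}$, let $W\cC$ denote $\cC$ with all weights multiplied by $W$. We use three kinds of centers, each with a number $W$.
\begin{enumerate}
\item[(T)] $\{(z_i,b_i),(z_j,b_j)\}$ with $i\neq j$, and $W=0$.
\item[(M)] $W\cC\cup\{(z_i,b_i)\}$. This is allowed if $b_i\gamma_i\geq W\mu$ for all $\xi\in Z\cap V(z_i)$ and all $(\gamma,\mu)\in\cB_\xi$.
\item[(O)] $W\cC$ with $W=L$. This is allowed if $k>0$ and all $\cB_\xi$ are empty.
\end{enumerate}
The remaining entries of $b$ are zero. In (M), the inequality makes the generators $(z^\gamma,W\mu)$ redundant. So by (iii) all three are centers, with $d_j=Ww_j$ and $\kappa=W\sum w_j$. After blowing up, we set
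\[
I'=\sigma^{-W}I\cO_{B'},\qquad\cC'=\{(h/\sigma^{W\lambda},\lambda)\mid(h,\lambda)\in\cC\},\qquad\gamma'=(\gamma,\ b\cdot\gamma-W\mu).
\]
Thus $(z')^{\gamma'}=z^\gamma/\sigma^{W\mu}$, and $\cC'$ consists of regular formulas.

\begin{Lem}
Each allowed move preserves {\rm(i)--(iii)}. A point $\xi'\in Z'=V(\cC')$ maps to a point $\xi\in Z$, and we may take $\cB_{\xi'}$ to be the transform of $\cB_\xi$.
\end{Lem}

\begin{proof}
Condition (ii) follows from Lemma~\ref{Lem:transform}.

For (i), let $\xi'\mapsto\xi$ and $v<w$. If the move is (T), or if $\xi$ is outside the center, then $I'=I\hO_{\xi'}$ at $\xi'$. Lemma~\ref{Lem:transform}, applied to $v$ with $W=0$, shows that $I'$ is not $v$-singular. Otherwise, the same lemma applied to $w$ gives $y_j'\in F_{w,j}(I')^{w_j}$. We conclude by (B2) and Lemma~\ref{Lem:forced}.

For (iii), let $\xi'\in Z'$. Clearly $\xi\in Z$. The transforms $y_j/\sigma^{Ww_j}$ and $z^\gamma/\sigma^{W\mu}$ of the generators in (iii) are regular at $\xi'$. Each of the two generating sets in (iii) lies in the filtration generated by the other, and this relation passes to the transforms. In particular, the $y_j/\sigma^{Ww_j}$, $j\leq k$, vanish at $\xi'$. They are part of a system of coordinates by (B1) or (B2), and they are forced by Lemma~\ref{Lem:transform}.
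\end{proof}

\subsection{Ordering the monomials}
To $(\gamma,\mu)\in\cB$ attach the vector $\zeta=\gamma/\mu$. We first arrange that, at every point $\xi$, the restrictions of these vectors to $S(\xi)$ are totally ordered for the componentwise order. A similar ordering is used for binomial ideals in \cite[Section~6]{AS}.

Under every move, a difference $\chi$ of two of the vectors becomes $(\chi,b\cdot\chi)$. Hence two vectors comparable at $\xi$ remain comparable at all points above $\xi$. Fix a difference $\chi$. For each pair $i,j$ with $\chi_i>0>\chi_j$, perform (T) with $b_i\chi_i+b_j\chi_j=0$. The new entry of $\chi$ is zero, and from then on $z_i$ and $z_j$ have no common zero. Once all pairs are treated, no $S(\xi)$ carries entries of $\chi$ of opposite signs. We do this for each difference in turn.

\subsection{Removing the monomials}
The set $\cB_\xi$ varies with the point and with the coefficients, so we need moves that are allowed whatever it is. We use descending induction on $q$ in the statement:
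\begin{itemize}
\item[$(*_q)$] For each $\xi\in Z$, at most $q$ members of $\cB$ have a positive entry in $S(\xi)$.
\end{itemize}
This is trivial for $q=|\cB|$. Assume $(*_q)$ with $q\geq1$. For each index $i$, let $\bar\zeta_i$ be the $q$-th largest of the numbers $\zeta_i$, counted with multiplicity. Since the vectors are totally ordered on $S(\xi)$, the restriction of $\bar\zeta$ to $S(\xi)$ is the $q$-th largest of their restrictions.

Let $\xi\in Z$ and $(\gamma,\mu)\in\cB_\xi$. Then $z^\gamma$ vanishes at $\xi$, so $\zeta=\gamma/\mu$ has a positive entry in $S(\xi)$. So does every vector that is at least $\zeta$ on $S(\xi)$. By $(*_q)$,
\begin{equation}\label{Eq:allowed}
\zeta\geq\bar\zeta\quad\text{on }S(\xi).
\end{equation}
For each $i$ with $\bar\zeta_i>0$ in turn, perform (M) with $W/b_i=\bar\zeta_i$. These moves are allowed by \eqref{Eq:allowed}, because a move does not change the existing entries of the vectors.

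Consider one of these moves and a point $\xi'\in Z'$ over $\xi$. If $i\notin S(\xi)$, then $S(\xi')=S(\xi)$. If $i\in S(\xi)$, then $\xi$ lies in the center. As $y'_1,\dots,y'_k$ vanish at $\xi'$, (B2) gives $z_i'(\xi')\neq0$. So $S(\xi')$ arises from $S(\xi)$ by replacing $i$ with the new index, where the entry of $\zeta'$ is $b_i(\zeta_i-\bar\zeta_i)$.

Consequently, a vector with $\zeta\leq\bar\zeta$ on $S(\xi)$ has, after all these moves, no positive entry in $S(\xi')$ for any $\xi'\in Z'$ above $\xi$. At most $q-1$ of the vectors fail the inequality $\zeta\leq\bar\zeta$ on $S(\xi)$. This proves $(*_{q-1})$.

\subsection{Proof of Theorem~\ref{Thm:princ}}
When $(*_0)$ is reached, all $\cB_\xi$ are empty. If $k=0$, then (ii) and (iii) say that $I\hO_\xi=0$ for $\xi\in Z$, so $Z$ is empty. If $k>0$, perform (O). Then $Z'$ is empty by the definition of $B'$. In both cases, (ii) shows that the resulting ideal is nowhere $w$-singular. Together with (i), this is \eqref{Eq:goal}. The statement on the centers is clear from the list of moves. \qed

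\section{Simultaneous resolution, subvarieties and integrals}\label{Sec:main}

\subsection{Proof of Theorem~\ref{Thm:A}}\label{Sec:proofA}
The construction of $Y$ commutes with field extensions, and the conclusions can be checked after one. So we may assume that $K$ is algebraically closed.

Fix a sign pattern $\alpha$. Starting from $B_0$, apply Theorem~\ref{Thm:princ} to $\langle f_1,\dots,f_a\rangle$, and then to $\langle f_1\rangle,\dots,\langle f_a\rangle$. Monomials in the $s_j$ pull back to such monomials. We obtain a symbolic tower on which these ideals are generated by $s^{D_0},\dots,s^{D_a}$, with $D_i\in\Lambda^r_{\geq0}$.

The proof of Proposition~\ref{Prop:fanta} can be carried out with formulas. The $g_l$ come from $\Lambda[x,T]$, and $M$ has entries in $\Lambda_{\geq0}$. We choose $\theta$ over the ordered field of fractions of $\Lambda$ and clear denominators. The conditions on $\theta$, and the list of maximal cones, are determined by the signs of finitely many determinants in $\Lambda$. So they are the same for all instances near $\alpha$. Lifting from $\Lambda$ to $\IZ[A]$, we get a template with $Y=[B/G]$ near $\alpha$.

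Near $\alpha$, all weights are invertible in $K$, so $Y$ is a smooth Deligne--Mumford stack, proper over $\IA^m$. By induction along the tower, no center meets the preimage of the complement of $V(x_1\cdots x_mf_1\cdots f_a)$. This proves (1). The divisors in (2) are the $V(z_i)$. Finally, \eqref{Eq:Omega} gives the formula for $K_{Y/\IA^m}$. Each move has $\kappa>0$ or $b\neq0$, so $\nu_j\in\Lambda_{>0}$.

Thus all conclusions hold for the $\Phi_\alpha$-close instances, for some finite set $\Phi_\alpha\subset\IZ[A]$. Let $\Delta$ be the product of the $P\in\Phi_\alpha$ with $\alpha(P)\neq0$. The sign patterns agreeing with $\alpha$ on $\Phi_\alpha$ form an open neighborhood of $\alpha$. By compactness, finitely many of these neighborhoods cover all sign patterns. The signs of the polynomials in the union of the corresponding sets $\Phi_\alpha$ define the required partition. \qed

\subsection{Proof of Theorem~\ref{Thm:B}}\label{Sec:proofB}
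Again let $K$ be algebraically closed. Consider the part of the above tower that principalizes $\langle f_1,\dots,f_a\rangle$, and fix a smooth point of $X^\circ$. The transformed ideal eventually becomes the unit ideal, so there is a first center containing a point $\xi$ above it. Up to that step, the tower is a product with a torus near our point. Hence $S(\xi)=\varnothing$, and the current ideal $I$ is generated at $\xi$ by $k$ coordinates. In particular the move is of kind (O), say for the weight sequence $w$.

By (i)--(iii) and Lemma~\ref{Lem:Leibniz}(2), $w$ is the least sequence for which $I$ is $w$-singular at $\xi$. For an ideal generated by $k$ coordinates, this sequence is $(1,\dots,1)$ of length $k$, by Lemmas~\ref{Lem:Leibniz}(2) and~\ref{Lem:forced}. Each weight sequence is treated only once. So the step in question is the same for all smooth points and all instances.

Truncate the tower just before this step, and form its template as in Section~\ref{Sec:proofA}, enlarging $\Phi_\alpha$ if necessary. If there is no such step, then $X^\circ$ is empty whenever the hypothesis holds, and any template satisfying (1) and (2) will do. No earlier center meets the preimage of the smooth locus of $X^\circ$. This preimage has codimension $k$ and lies in the $G$-invariant set $Z$. By (iii), $Z$ is smooth of codimension $k$ and transverse to $V(z_1\cdots z_n)$. The closure of the preimage is therefore a union of connected components of $Z$, and its quotient by $G$ is the proper transform of $X$. \qed

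\subsection{Proof of Theorem~\ref{Thm:C}}\label{Sec:proofC}
We treat $\langle f_1\rangle,\dots,\langle f_a\rangle$ in this order, and then $\langle f_1,\dots,f_a\rangle$. From the moment we begin treating $f_i$, we replace $\Lambda[x,T]$ in the definition of formulas by the ring $\cP_i$ of polynomials over $\Lambda$ in the coefficients and in the powers $x_k^\gamma$ and $f_l^\gamma$, for $l<i$ and $\gamma\in\Lambda_{\geq0}$. This ring contains $f_i$.

The special form of formulas was used in two places. First, we needed stability under $x_k\,\partial/\partial x_k$. This follows from the chain rule and induction on $i$, since $\gamma>0$ in $\Lambda$ implies $\gamma-1\geq0$.

Second, in the first paragraph of the proof of Lemma~\ref{Lem:uniform}, we needed every formula to have the form $h/z^\gamma$ with $h\in\cR$, once the $z_i$ are uniform. Wherever $\cP_i$ is in use, we have $f_l=s^{D_l}U_l$ for $l<i$, where $U_l$ is a unit given by a formula over $\cP_l$. By induction on $l$, this unit is uniform. By Lemma~\ref{Lem:series}(1), so are its powers $U_l^\gamma$. Hence formulas over $\cP_i$ have the required form, and the rest of the proof is unchanged. \qed

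\subsection{Proof of Corollary~\ref{Cor:D}}\label{Sec:proofD}
The tower is defined over $K$. We transfer the integral to the $K$-analytic manifold $B(K)$. Let $\pi\colon B(K)\to K^m$ be the projection, and let $C_0$ be a compact open set containing the support of $\varphi$.

There is a compact open $C\subset B(K)$ with $\pi^{-1}(C_0)=G(K)\,C$. To see this, it suffices to treat one blow-up $B'\to B$. Any point of $B'(K)$ can be moved by $K^\times$ so that
\[
q^{-1}<\max_{(h,\lambda)\in\cJ}|h/\sigma^\lambda|^{1/\lambda}\leq1 .
\]
Over a compact subset of $B(K)$, this condition also bounds $|\sigma|$, and it defines a compact subset of $B'(K)$.

Since $Y$ is separated, $G(K)$ acts properly. So the function
\[
\psi(\xi)=\mathbf 1_C(\xi)\big/\operatorname{vol}\{g\in G(K)\mid g\xi\in C\},
\]
extended by zero outside $C$, is locally constant with compact support. Its integral over $G(K)$ along each orbit in $\pi^{-1}(C_0)$ is $1$. Here we use the Haar measure $|d\log s|$. For $\operatorname{Re}\tau_i>0$, Fubini's theorem on $B\setminus V(s_1\cdots s_r)=U\times G$ gives
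\[
\int_{K^m}\varphi\prod_i|f_i|^{\tau_i}|dx|=\int_{B(K)}(\varphi\circ\pi)\,\psi\prod_i|f_i|^{\tau_i}\,|dx\wedge d\log s| .
\]
We finish as in Igusa's proof of rationality \cite{Ig}. Partition $C$ into finitely many small coordinate boxes, on each of which the $s_j$ that vanish somewhere are among the coordinates. By Theorem~\ref{Thm:A}(3) and \eqref{Eq:Omega}, the integrand on a box is a constant, times a monomial in the $q^{\pm\tau_i}$, times
\[
\prod_j|s_j|^{\nu_j-1+\sum_{i\ge1}D_{ij}\tau_i},
\]
where the product runs over these coordinates. Integration in $s_j$ produces the denominator $1-q^{-\nu_j-\sum_{i\ge1}D_{ij}\tau_i}$, and each $j$ occurs at most once. \qed

\begin{thebibliography}{BGMW}

\bibitem[AQ]{AQ} D.~Abramovich and M.~H.~Quek, \emph{Logarithmic resolution via multi-weighted blow-ups}, arXiv:2112.06361.

\bibitem[AS]{AS} D.~Abramovich and B.~Schober, \emph{Desingularization of binomial varieties using toric Artin stacks}, arXiv preprint, 2022.

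\bibitem[ATW]{ATW} D.~Abramovich, M.~Temkin and J.~W{\l}odarczyk, \emph{Functorial embedded resolution via weighted blowings up}, Algebra Number Theory \textbf{18} (2024).

\bibitem[BGMW]{BGMW} E.~Bierstone, D.~Grigoriev, P.~Milman and J.~W{\l}odarczyk, \emph{Effective Hironaka resolution and its complexity}, Asian J. Math. \textbf{15} (2011); arXiv:1206.3090.

\bibitem[Br]{Br} M.~J.-L.~Brais, \emph{Streamlining resolution of singularities with weighted blow-ups}, arXiv:2512.01859.

\bibitem[CLS]{CLS} D.~Cox, J.~Little and H.~Schenck, \emph{Toric varieties}, Grad. Stud. Math. 124, Amer. Math. Soc., 2011.

\bibitem[FMZ]{FMZ} C.~Fuchs, V.~Mantova and U.~Zannier, \emph{On fewnomials, integral points, and a toric version of Bertini's theorem}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem[Ga]{Ga} A.~Gabrielov, \emph{Multiplicities of Pfaffian intersections, and the {\L}ojasiewicz inequality}, Selecta Math. \textbf{1} (1995).

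\bibitem[GS]{GS} A.~Geraschenko and M.~Satriano, \emph{Toric stacks I: The theory of stacky fans}, Trans. Amer. Math. Soc. \textbf{367} (2015).

\bibitem[GPT]{GPT} P.~D.~Gonz\'alez P\'erez and B.~Teissier, \emph{Embedded resolutions of non necessarily normal affine toric varieties}, C. R. Math. Acad. Sci. Paris \textbf{334} (2002).

\bibitem[Hi]{Hi} H.~Hironaka, \emph{Characteristic polyhedra of singularities}, J. Math. Kyoto Univ. \textbf{7} (1967).

\bibitem[Ig]{Ig} J.~Igusa, \emph{An introduction to the theory of local zeta functions}, Amer. Math. Soc. and International Press, 2000.

\bibitem[Kh]{Kh} A.~G.~Khovanskii, \emph{Fewnomials}, Transl. Math. Monogr. 88, Amer. Math. Soc., 1991.

\bibitem[Ko]{Ko} J.~J.~Kohn, \emph{Subellipticity of the $\bar\partial$-Neumann problem on pseudo-convex domains: sufficient conditions}, Acta Math. \textbf{142} (1979).

\bibitem[LMPZ]{LMPZ} S.~Lapointe, M.~Matviichuk, B.~Pym and B.~Zupancic, \emph{Weighted blowups and 3d Poisson desingularizations}, arXiv:2604.16698.

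\bibitem[McQ]{McQ} M.~McQuillan, \emph{Very functorial, very fast, and very easy resolution of singularities}, Geom. Funct. Anal. \textbf{30} (2020).

\bibitem[PS]{PS} A.~Perry and S.~Schreieder, \emph{Resolution of singularities in large characteristic}, in: Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.

\bibitem[Qu]{Qu} M.~H.~Quek, \emph{Logarithmic resolution via weighted toroidal blow-ups}, Algebr. Geom. \textbf{9} (2022).

\bibitem[QR]{QR} M.~H.~Quek and D.~Rydh, \emph{Weighted blow-ups}, preprint, 2022.

\bibitem[Te]{Te} J.~Tevelev, \emph{On a question of B.~Teissier}, Collect. Math. \textbf{65} (2014); arXiv:1208.3173.

\bibitem[Va]{Va} A.~N.~Varchenko, \emph{Zeta-function of monodromy and Newton's diagram}, Invent. Math. \textbf{37} (1976).

\bibitem[W1]{W1} J.~W{\l}odarczyk, \emph{Functorial resolution by torus actions}, arXiv:2203.03090.

\bibitem[W2]{W2} J.~W{\l}odarczyk, \emph{Cox rings of morphisms and resolution of singularities}, arXiv:2301.12452.

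\end{thebibliography}

\end{document}
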